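\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}

\title[Unstable characteristic classes of K3 bundles]{Unfolding of modular symbols and unstable characteristic classes of K3 bundles}
\author{Claude}
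\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We lift orthogonal modular forms of signature~$(2,n)$ and weight~$n$ to the cohomology of the full orthogonal group of the even unimodular lattice of signature~$(3,n+1)$. By unfolding the lift at a cusp, we prove that it is injective on forms without constant term.
For~$n=18$ this yields two independent rational characteristic classes of degree~$38$ for smooth K3 bundles. In particular, the rational cohomology of the monodromy group of the K3 manifold is not generated by stable classes, and that of the moduli space of its Ricci-flat metrics is not generated by Miller--Morita--Mumford classes.
In general signature, the same computation gives an exact sequence relating the cohomology of orthogonal groups of consecutive Witt indices.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider the rational characteristic classes of smooth bundles whose fibre is the K3 manifold~$K$, that is, the cohomology of~$B\Diff(K)$.
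The lattice~$L=H^2(K,\ZZ)$ is even and unimodular of signature~$(3,19)$.
By the work of Borcea~\cite{Borcea} and Donaldson~\cite{Donaldson}, the image of~$\Diff(K)$ in~$\Or(L)$ is the index~$2$ subgroup~$\Gamma=\Or^+(L)$ preserving the orientation of positive definite~$3$-planes.
Every cohomology class of~$\Gamma$ therefore defines a characteristic class which depends only on the monodromy of the bundle.

The \emph{stable} classes of~$\Gamma$ are the polynomials in the first Pontryagin class of the bundle of positive~$3$-planes.
They were studied by Giansiracusa~\cite{Gi} and Giansiracusa--Kupers--Tshishiku~\cite{GKT}, who used them to prove the non-vanishing of certain generalized Miller--Morita--Mumford classes and to solve the Nielsen realization problem for the full mapping class group of~$K$ in the negative.
Tshishiku~\cite{Ts} constructed unstable characteristic classes by means of geometric cycles, but only for bundles whose monodromy lies in suitable subgroups of finite index in~$\Gamma$.
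This leaves the following question, which to our knowledge has remained open.
Does~$\Gamma$ itself have unstable rational cohomology, and if so, is it seen by smooth K3 bundles?

In this article we answer both parts affirmatively.
Let~$\cM$ be the moduli space of Ricci-flat metrics of volume one on~$K$.
There are natural maps
\begin{equation}\label{eq;chain}
H^*(\Gamma,\QQ)\longrightarrow H^*\big(\pi_0\Diff(K),\QQ\big)\longrightarrow H^*\big(B\Diff(K),\QQ\big)\longrightarrow H^*(\cM,\QQ);
\end{equation}
see Section~\ref{sec;K3} for the last one.

\begin{thm}\label{thm;K3}
In degree~$38$, the composition of the maps~\eqref{eq;chain} has rank at least~$2$.
\end{thm}

Stable classes and Miller--Morita--Mumford classes have degree divisible by~$4$, so the classes of Theorem~\ref{thm;K3} do not lie in the rings that they generate.
We prove only a lower bound, and do not determine~$H^{38}(\Gamma,\QQ)$.

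Let us describe the construction.
Let~$L=M\oplus U$ be an even unimodular lattice of signature~$(3,n+1)$, where~$n\ge10$ and~$U$ is a hyperbolic plane.
We denote by~$X_L$ the Grassmannian of maximal positive definite subspaces of~$L\otimes\RR$, and by~$X_L^\circ$ the open subset of those which are not orthogonal to any~$\delta\in L$ with~$(\delta,\delta)=-2$.
Every hyperbolic plane~$H\subset L$ defines a totally geodesic submanifold~$X_{L,H}\cong\RR_{>0}\times X_M$ of codimension~$n+2$ in~$X_L$.

Let~$M_n^0$ be the space of holomorphic modular forms of weight~$n$ for~$\Or^+(M)$ whose Fourier expansion has no constant term.
Such a form~$F$ gives rise to a closed~$n$-form~$\alpha_F$ on~$X_M$.
We place a copy of~$\alpha_F$ on each~$X_{L,H}$ and sum over~$H$.
The result is a closed~$\Or(L)$-invariant current~$\Lambda(\alpha_F)$ of degree~$2n+2$ on~$X_L$, which we call the \emph{hyperbolic lift} of~$\alpha_F$; see Definition~\ref{def;lift}.

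\begin{thm}\label{thm;injintro}
The map
\[
M_n^0\longrightarrow H^{2n+2}\big(\Or(L),\CC\big),\qquad F\longmapsto[\Lambda(\alpha_F)],
\]
is injective, and remains injective after restriction to~$\Or(L)\backslash X_L^\circ$.
\end{thm}

The proof goes as follows.
Near a cusp, the quotient of~$X_L$ is a torus bundle over a quotient of~$X_M\times\RR_{>0}$, and we write~$R$ for the integration along its fibres.
In Section~\ref{sec;unfolding} we unfold the sum defining~$\Lambda$ against this integral, and obtain
\begin{equation}\label{eq;introunf}
R\big(\Lambda(\alpha)\big)=\alpha\pm\Lambda\big(R(\alpha)\big),
\end{equation}
where the operators on the right-hand side are those attached to~$M$.
Since~$R(\alpha_F)$ is a multiple of the constant term of~$F$, we may recover~$\alpha_F$ from its lift.
In Section~\ref{sec;inj} we show by mixed Hodge theory that~$\alpha_F$ is not exact.
For~$n=18$, the modular forms in question are invariants of Weierstrass equations of elliptic K3 surfaces.
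We count them in Section~\ref{sec;K3} and deduce Theorem~\ref{thm;K3}.

The submanifolds~$X_{L,H}$ are generalized modular symbols in the sense of Ash--Borel~\cite{AB}, to whom the idea of testing them against unipotent cycles is due.
In~\cite{AB} and~\cite{Ts}, unwanted intersections are controlled by passing to subgroups of finite index.
Here we compute them instead, and they form the second summand of~\eqref{eq;introunf}.
For general linear groups, identities of the same kind underlie the Hopf algebra structures of Ash--Miller--Patzt~\cite{AMP} and Brown--Chan--Galatius--Payne~\cite{BCGP}, although we do not use their results.

Formula~\eqref{eq;introunf} holds in general signature.
In Section~\ref{sec;general} we deduce from it the following result.
For an indefinite even unimodular lattice~$L$ of signature~$(p,q)$, we write~$\cH^j(L)=H^j(\Or(L),\det^{p-1})$, with complex coefficients.

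\begin{thm}\label{thm;exact}
Let~$N$ be an indefinite even unimodular lattice of rank~$n$, and let~$M=N\oplus U$ and~$L=M\oplus U$.
For every~$j$, the sequence
\[
\cH^{j+n+2}(L)\xrightarrow{\ R\ }\cH^{j}(M)\xrightarrow{\ R\ }\cH^{j-n}(N)
\]
is exact.
\end{thm}

\section{The Grassmannian and the constant term map}\label{sec;grass}

In this section we fix our conventions on currents, recall the horospherical coordinates on the Grassmannian, and construct the map~$R$.

Let~$\big(L,(\cdot,\cdot)\big)$ be an even unimodular lattice of signature~$(p,q)$, where~$p,q\ge2$.
We recall from~\cite[Chapter~V]{Serre} that~$p\equiv q \bmod 8$, and that an indefinite even unimodular lattice is determined by its signature.
We fix a splitting
\[
L=M\oplus U,\qquad U=\ZZ e\oplus\ZZ e',\qquad (e,e)=(e',e')=0,\quad (e,e')=1.
\]
The lattice~$M$ is indefinite, of signature~$(p-1,q-1)$.
We write~$L_\RR=L\otimes\RR$.

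\subsection{Equivariant currents}\label{sec;currents}
By a current we mean a complex differential form with distributional coefficients.
Let~$Y$ be an~$\Or(L)$-invariant open subset of~$X_L$.
We say that a current~$T$ on~$Y$ is \emph{equivariant} if
\[
g^*T=\det(g)^{p-1}\,T\qquad\text{for every $g\in\Or(L)$.}
\]
We use the same terminology for every indefinite lattice, with its own value of~$p$.
For instance, the relevant character of~$\Or(M)$ is~$\det^{p-2}$.

The group~$\Or(L)$ acts properly on~$Y$.
Hence equivariant currents, and likewise equivariant smooth forms, compute the equivariant cohomology of~$Y$ with coefficients in~$\det^{p-1}$.
For the contractible space~$Y=X_L$ this is~$\cH^*(L)$.
The cohomology does not change if we multiply~$Y$ by an interval with trivial action.

We call an invariant open subset~$\Omega\subset Y$ \emph{small} if its image in~$\Or(L)\backslash Y$ is relatively compact.
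A cohomology class that vanishes on every small open subset of~$Y$ is zero.
In fact, let~$G\subset\SO(L)$ be a torsion-free subgroup of finite index.
The equivariant cohomology embeds in that of the manifold~$G\backslash Y$, where classes are detected by compact cycles.

\subsection{Horospherical coordinates}
For~$z\in X_L$, let~$\sigma_z$ be the involution of~$L_\RR$ that equals~$1$ on~$z$ and~$-1$ on~$z^\perp$.
The form~$\|\lambda\|_z^2=(\lambda,\sigma_z\lambda)$ is positive definite.
It satisfies~$\|\lambda\|_z^2\ge-(\lambda,\lambda)$, with equality if and only if~$\lambda\perp z$.

For~$x\in M_\RR$, the Eichler transformation~$E_x\in\SO(L_\RR)$ is given by
\[
E_x(e)=e,\qquad E_x(m)=m-(m,x)e,\qquad E_x(e')=e'+x-\tfrac12(x,x)e,
\]
where~$m\in M_\RR$.
We have~$E_xE_y=E_{x+y}$.
The map
\begin{equation}\label{eq;coord}
X_M\times\RR_{>0}\times M_\RR\longrightarrow X_L,\qquad (w,t,x)\longmapsto E_x\big(w\oplus\RR(te+t^{-1}e')\big),
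\end{equation}
is a diffeomorphism; compare~\cite[Section~5]{Bo}.
To invert it, note that~$t$ and~$x$ are determined by~$\sigma_z(e)=t^{-2}E_x(e')$.
In these coordinates~$E_y$ acts by~$x\mapsto x+y$, and~$g\in\Or(M)$ acts by~$(w,t,x)\mapsto(gw,t,gx)$.

Let~$\lambda=ae+be'+m$ with~$m\in M_\RR$, and let~$z=(w,t,x)$.
Applying~$E_{-x}$ to~$\lambda$, we find
\begin{equation}\label{eq;majorant}
\|\lambda\|_z^2=t^2b^2+\|m-bx\|_w^2+t^{-2}\Big(a+(m,x)-\tfrac b2(x,x)\Big)^2.
\end{equation}

\subsection{The constant term map}
We fix an orientation of~$M_\RR$.
An equivariant current~$T$ on~$X_L$ is invariant under~$E_m$ for every~$m\in M$, so it descends to~$X_M\times\RR_{>0}\times(M_\RR/M)$.

\begin{defi}
The \emph{constant term} of~$T$ is the current~$R(T)$ on~$X_M\times\RR_{>0}$ obtained by integrating~$T$ along the torus~$M_\RR/M$.
\end{defi}

We write the differentials of the fibre on the right, so that~$R$ commutes with~$d$.
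An element~$g\in\Or(M)$ multiplies the orientation of the torus by~$\det(g)$.
Hence~$R(T)$ is equivariant, and~$R$ induces a map
\[
R\colon\cH^{j+p+q-2}(L)\longrightarrow\cH^{j}(M).
\]
To define~$R(T)$ on an open subset~$B$ of~$X_M\times\RR_{>0}$, it is enough that~$T$ is defined on~$B\times M_\RR$.

\section{The hyperbolic lift}\label{sec;lift}

In this section we construct a map~$\Lambda$ in the direction opposite to that of~$R$.

A \emph{hyperbolic plane} in~$L$ is a sublattice~$H$ isometric to~$U$.
It satisfies~$L=H\oplus H^\perp$ and~$H^\perp\cong M$.
Hence~$\Or(L)$ acts transitively on the set of hyperbolic planes, and the stabilizer of~$U$ is~$\Or(U)\times\Or(M)$.
We define
\[
X_{L,H}=\big\{z\in X_L : z=(z\cap H_\RR)\oplus(z\cap H_\RR^\perp)\big\}.
\]
In the coordinates~\eqref{eq;coord}, the submanifold~$X_{L,U}$ is given by~$x=0$.

\begin{lemma}\label{lemma;norms}
Let~$H$ be a hyperbolic plane with isotropic basis~$u,u'$, where~$(u,u')=1$.
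If~$z\in X_{L,H}$, then~$\|u\|_z\|u'\|_z=1$.
In particular, the family of all~$X_{L,H}$ is locally finite.
\end{lemma}

\begin{proof}
By transitivity we may assume that~$H=U$.
Then~$z=(w,t,0)$, and~\eqref{eq;majorant} gives~$\|e\|_z=t^{-1}$ and~$\|e'\|_z=t$.

If~$z$ varies in a compact set, the norms of non-zero lattice vectors are bounded away from zero.
The first assertion then bounds~$\|u\|_z$ and~$\|u'\|_z$ from above, which leaves finitely many choices of~$H$.
\end{proof}

Let~$\delta_U$ be the closed current Poincar\'e dual to~$X_{L,U}=\{x=0\}$, co-oriented by the orientation of~$M_\RR$.
If~$\alpha$ is a smooth form on~$X_M$, we regard it as a form on~$X_L$ by means of the coordinate~$w$.
The current~$\alpha\wedge\delta_U$ depends only on the restriction of this form to~$X_{L,U}$, where~$w=z\cap M_\RR$.

\begin{lemma}\label{lemma;orient}
If~$\alpha$ is equivariant, then~$\gamma^*(\alpha\wedge\delta_U)=\det(\gamma)^{p-1}\,\alpha\wedge\delta_U$ for every~$\gamma\in\Or(U)\times\Or(M)$.
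\end{lemma}

\begin{proof}
Let~$s_+$ and~$s_-$ be the characters giving the action of an isometry on the orientation of maximal positive and maximal negative definite subspaces, so that~$s_+s_-=\det$.
At~$z=\ell\oplus w$, with~$\ell\subset U_\RR$ and~$w\subset M_\RR$, the normal space of~$X_{L,U}$ is
\[
\Hom(\ell,w^\perp)\oplus\Hom(w,\ell^\perp),
\]
where the orthogonal complements are taken in~$M_\RR$ and~$U_\RR$ respectively.
Since~$\dim w=p-1$ and~$\dim w^\perp=q-1$, the isometry~$\gamma=(h,g)$ multiplies the co-orientation by
\[
s_+(h)^{q-1}s_-(g)\cdot s_+(g)\,s_-(h)^{p-1}=\det(h)^{p-1}\det(g).
\]
Here we used that~$p\equiv q\bmod2$.
It remains to recall that~$g^*\alpha=\det(g)^{p-2}\alpha$.
\end{proof}

\begin{defi}\label{def;lift}
The \emph{hyperbolic lift} of an equivariant smooth form~$\alpha$ on~$X_M$ is the current
\begin{equation}\label{eq;lift}
\Lambda(\alpha)=\sum_{H}\Lambda_H(\alpha),\qquad\text{where}\qquad\Lambda_{H}(\alpha)=\det(\gamma)^{p-1}\,\gamma^*(\alpha\wedge\delta_U).
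\end{equation}
The sum runs over all hyperbolic planes of~$L$, and~$\gamma\in\Or(L)$ is any isometry mapping~$H$ to~$U$.
\end{defi}

By Lemma~\ref{lemma;orient}, the summand~$\Lambda_H(\alpha)$ does not depend on the choice of~$\gamma$.
It is supported on~$X_{L,H}$, so the sum is locally finite by Lemma~\ref{lemma;norms}.
The current~$\Lambda(\alpha)$ is equivariant and~$d\Lambda(\alpha)=\Lambda(d\alpha)$.
We obtain a map
\[
\Lambda\colon\cH^{j}(M)\longrightarrow\cH^{j+p+q-2}(L).
\]
The same formula lifts equivariant forms on~$X_M\times\RR_{>0}$ to equivariant currents on~$X_L\times\RR_{>0}$, and again commutes with~$d$.

\section{The unfolding of the hyperbolic lift}\label{sec;unfolding}

In this section we compute the constant term of~$\Lambda(\alpha)$.
We assume that~$p,q\ge3$, and split off a second hyperbolic plane
\[
M=N\oplus U_1,\qquad U_1=\ZZ f\oplus\ZZ f',
\]
where~$f$ and~$f'$ are isotropic and~$(f,f')=1$.
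The lattice~$N$ is indefinite, so the constructions of Sections~\ref{sec;grass} and~\ref{sec;lift} apply to this splitting as well.
We denote the resulting operators again by~$R$ and~$\Lambda$.

\begin{thm}\label{thm;unfolding}
Let~$\Omega\subset X_M$ be a small open subset.
There exists~$t_0>0$ such that, for every equivariant smooth form~$\alpha$ on~$X_M$, we have
\[
R\big(\Lambda(\alpha)\big)=\alpha\pm\Lambda\big(R(\alpha)\big)\qquad\text{on $\Omega\times(t_0,\infty)$.}
\]
\end{thm}

The sign depends on the chosen orientations, and plays no role in what follows.
We first determine which summands of~\eqref{eq;lift} are visible near the cusp.

\begin{lemma}\label{lemma;cusp}
Let~$\Omega\subset X_M$ be a small open subset.
There exists~$t_0>0$ with the following property.
If~$X_{L,H}$ contains a point~$z=(w,t,x)$ with~$w\in\Omega$ and~$t>t_0$, then either~$e\in H$ or~$H\subset e^\perp$.
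\end{lemma}

\begin{proof}
Since~$\Omega$ is small, there exists~$c\in(0,1]$ such that~$\|m\|_w\ge c$ for all~$w\in\Omega$ and all non-zero~$m\in M$.
Put~$t_0=1/c$.
By~\eqref{eq;majorant}, a lattice vector~$\lambda\notin e^\perp$ satisfies~$\|\lambda\|_z\ge t>1/c$.
A lattice vector~$\lambda=ae+m\in e^\perp$ with~$m\neq0$ satisfies~$\|\lambda\|_z\ge\|m\|_w\ge c$.
Thus~$\|\lambda\|_z\ge c$ for every~$\lambda\in L\setminus\ZZ e$.

Let~$u,u'$ be an isotropic basis of~$H$ with~$(u,u')=1$, and suppose that~$e\notin H$.
Since~$u$ and~$u'$ are primitive, they do not lie in~$\ZZ e$, so both have norm at least~$c$.
By Lemma~\ref{lemma;norms} both have norm at most~$1/c$.
Therefore they lie in~$e^\perp$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm;unfolding}]
Let~$t_0$ be as in Lemma~\ref{lemma;cusp}.
The two cases of that lemma exclude each other.
We gather the hyperbolic planes of each type into orbits under the translations~$E_m$, where~$m\in M$, and unfold the integral over~$M_\RR/M$ against each orbit.

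Suppose first that~$e\in H$.
Then~$H=\ZZ e\oplus\ZZ u'$ for a unique isotropic vector~$u'$ with~$(e,u')=1$.
Such a vector equals~$E_m(e')$ for a unique~$m\in M$.
These planes thus form one free orbit, namely that of~$U$.
Their contribution to~$R(\Lambda(\alpha))$ is
\[
\int_{M_\RR/M}\sum_{m\in M}E_m^*(\alpha\wedge\delta_U)=\int_{M_\RR}\alpha\wedge\delta_U=\alpha.
\]

Suppose now that~$H$ lies in~$L\cap e^\perp=M\oplus\ZZ e$.
The projection to~$M$ maps~$H$ isometrically onto a hyperbolic plane~$P\subset M$, and~$H$ is the graph of a homomorphism~$P\to\ZZ e$.
Since~$P$ is unimodular, every such graph is of the form~$E_m(P)$ with~$m\in P$.
Hence the planes lying over~$P$ form one orbit, and the stabilizer of~$P$ is~$N_P=M\cap P^\perp$.
The contribution of this orbit is the current
\[
I_P=\int_{M_\RR/N_P}\Lambda_P(\alpha).
\]

We compute it for~$P=U_1$, in which case~$N_P=N$.
The orthogonal complement of~$U_1$ in~$L$ is~$N\oplus U$, and the transformations~$E_x$ with~$x\in N_\RR$ fix~$U_1$ pointwise.
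Applying~\eqref{eq;coord} to~$N\oplus U$, we deduce that
\[
X_{L,U_1}=\big\{(\ell\oplus v,t,x) : \ell\in X_{U_1},\ v\in X_N,\ t>0,\ x\in N_\RR\big\}=X_{M,U_1}\times\RR_{>0}\times N_\RR.
\]
In~\eqref{eq;lift} we choose for~$\gamma$ the isometry which is the identity on~$N$ and interchanges~$e$ with~$f$, and~$e'$ with~$f'$.
Up to sign,~$\Lambda_{U_1}(\alpha)$ is then the Poincar\'e dual of~$X_{L,U_1}$ multiplied by~$\alpha(v,t,x)$.
The latter denotes the form~$\alpha$ written in the horospherical coordinates of~$X_M$ attached to~$M=N\oplus U_1$.

Integrating in the directions of~$M_\RR$ transversal to~$N_\RR$ removes the Dirac current of the condition~$x\in N_\RR$.
The remaining integral over~$N_\RR/N$ replaces~$\alpha(v,t,x)$ with~$R(\alpha)(v,t)$.
What is left is the Poincar\'e dual of~$X_{M,U_1}$ multiplied by~$R(\alpha)$, that is,
\[
I_{U_1}=\pm\Lambda_{U_1}\big(R(\alpha)\big).
\]

The group~$\Or(M)$ permutes the planes~$P$ transitively.
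It transforms both families~$\big(I_P\big)_P$ and~$\big(\Lambda_P(R(\alpha))\big)_P$ with the character~$\det^{p-2}$.
Therefore the previous equality holds for every~$P$, with the same sign.
Summing over~$P$ gives the second summand of the theorem.
\end{proof}

\section{The injectivity of the hyperbolic lift}\label{sec;inj}

In this section we prove Theorem~\ref{thm;injintro}.
We assume that~$(p,q)=(3,n+1)$ with~$n\ge10$, so that~$n$ is even, and~$M$ and~$N$ have signatures~$(2,n)$ and~$(1,n-1)$.
Equivariant currents on~$X_L$ are invariant, whereas those on~$X_M$ transform with the determinant.

\subsection{The differential form attached to a modular form}
Let~$C$ be one of the two components of the cone of positive vectors of~$N_\RR$.
We identify~$X_M$ with the tube domain~$N_\RR+iC$, by sending~$Z$ to the plane spanned by the real and imaginary parts of~$f'+Z-\frac12(Z,Z)f$.
The Eichler transformations attached to~$f$ act by the real translations of~$Z$.
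The subgroup~$\Or^+(M)=\ker(s_+)$ acts holomorphically.
The other coset in~$\Or(M)$ is represented by
\[
\iota=(-\mathrm{id}_N)\oplus\mathrm{id}_{U_1},
\]
which has determinant~$1$ and acts by~$Z\mapsto-\overline Z$.

Let~$dZ=dZ_1\wedge\dots\wedge dZ_n$, in coordinates given by an oriented basis of~$N$.
The Jacobian of~$g\in\Or^+(M)$ is~$\det(g)$ times the~$(-n)$-th power of its factor of automorphy.
Hence a holomorphic function~$F$ is a modular form of weight~$n$ and trivial character for~$\Or^+(M)$ if and only if the form~$\omega_F=F(Z)\,dZ$ satisfies
\[
g^*\omega_F=\det(g)\,\omega_F\qquad\text{for every $g\in\Or^+(M)$.}
\]
By the Koecher principle,~$F$ has a Fourier expansion~$\sum c_F(\lambda)\exp(2\pi i(\lambda,Z))$, where~$\lambda$ runs over~$N\cap\overline C$.
The space~$M_n^0$ is defined by the condition~$c_F(0)=0$.

Every primitive isotropic vector of~$M$ lies in a hyperbolic plane, and~$\iota$ fixes~$f$.
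It follows that~$\Or^+(M)$ is transitive on such vectors.
The forms in~$M_n^0$ therefore have vanishing constant term at every zero-dimensional cusp.

\begin{defi}
We define~$\alpha_F=\omega_F+\iota^*\omega_F$.
\end{defi}

This is a closed equivariant~$n$-form on~$X_M$, which depends linearly on~$F$.
The fibres of~$R$ are the tori on which~$\operatorname{Im}(Z)$ is constant.
Their dimension equals the degree of~$\alpha_F$, so~$R(\alpha_F)$ is a function.
Since~$\iota^*\omega_F=F(-\overline Z)\,d\overline Z$, it is the constant
\begin{equation}\label{eq;constterm}
R(\alpha_F)=2c_F(0).
\end{equation}

\subsection{Proof of the injectivity}
We define~$X_M^\circ\subset X_M$ in the same way as~$X_L^\circ\subset X_L$.
We need two lemmas.

\begin{lemma}\label{lemma;hodge}
If~$F\in M_n^0$ is non-zero, then the class of~$\alpha_F$ in the equivariant cohomology of~$X_M^\circ$ is non-zero.
\end{lemma}

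\begin{proof}
Let~$G$ be a neat normal subgroup of finite index in~$\Or(M)$, contained in~$\Or^+(M)\cap\SO(M)$.
The quotient~$Y=G\backslash X_M$ is a smooth quasi-projective variety of dimension~$n$, and~$Y^\circ=G\backslash X_M^\circ$ is the complement of a divisor.
It is enough to show that~$\alpha_F$ is not exact on~$Y^\circ$.

We use the following facts from~\cite[Section~3.2]{De}.
Let~$V$ be a smooth variety of dimension~$n$, with a smooth compactification whose boundary has normal crossings.
A non-zero logarithmic~$n$-form defines a non-zero class in the step~$\mathrm F^nH^n(V,\CC)$ of the Hodge filtration.
If its~$n$-fold residues vanish at all points where~$n$ boundary branches meet, then this class lies in the step~$W_{2n-1}$ of the weight filtration.

Let~$\overline Y$ be a smooth projective toroidal compactification of~$Y$.
The form~$\omega_F$ is logarithmic on~$\overline Y$; see~\cite[Section~3]{Mu}.
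The boundary is smooth over the one-dimensional cusps, so~$n$ branches can meet only over a zero-dimensional cusp.
At such a point, in the tube domain of that cusp, there are local coordinates~$q_j=\exp(2\pi i(\lambda_j,Z))$, and~$\omega_F$ is a constant multiple of~$F\bigwedge_j dq_j/q_j$.
Its~$n$-fold residue is thus a multiple of the constant term of~$F$, which vanishes.
Hence~$[\omega_F]\in W_{2n-1}H^n(Y,\CC)$.

The form~$\omega_F$ remains logarithmic on a normal crossings compactification of~$Y^\circ$ dominating~$\overline Y$, and restriction to~$Y^\circ$ respects both filtrations.
We conclude that
\[
0\neq[\omega_F]\in\mathrm F^n\cap W_{2n-1}\subset H^n(Y^\circ,\CC).
\]

The complex conjugate of~$\iota^*\omega_F$ is a holomorphic~$n$-form transforming with the determinant, so it comes from a modular form as well.
Hence~$[\iota^*\omega_F]\in\overline{\mathrm F^n}$.
If~$\alpha_F$ were exact on~$Y^\circ$, the class~$[\omega_F]$ would lie in~$\mathrm F^n\cap\overline{\mathrm F^n}\cap W_{2n-1}$.
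This intersection is zero, since~$\mathrm F^n\cap\overline{\mathrm F^n}=0$ in every pure Hodge structure of weight less than~$2n$.
\end{proof}

\begin{lemma}\label{lemma;walls}
If~$w\in X_M^\circ$ and~$t>\sqrt2$, then~$(w,t,x)\in X_L^\circ$ for every~$x\in M_\RR$.
\end{lemma}

\begin{proof}
Suppose that~$\delta=ae+be'+m\in L$ is orthogonal to~$z=(w,t,x)$, and that~$(\delta,\delta)=-2$.
Then~$\|\delta\|_z^2=2$, and~\eqref{eq;majorant} forces~$b=0$ and~$\|m\|_w^2\le2$.
Since~$(m,m)=(\delta,\delta)=-2$, the vector~$m$ is orthogonal to~$w$.
This contradicts~$w\in X_M^\circ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm;injintro}]
It suffices to prove the assertion on~$X_L^\circ$.
Let~$F\in M_n^0$, and suppose that~$\Lambda(\alpha_F)=dT$ on~$X_L^\circ$ for some invariant current~$T$.

Let~$\Omega$ be a small open subset of~$X_M^\circ$.
It is also small in~$X_M$, so we may choose~$t_0\ge\sqrt2$ as in Theorem~\ref{thm;unfolding}.
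By Lemma~\ref{lemma;walls}, the equivariant current~$R(T)$ is defined on~$\Omega\times(t_0,\infty)$.
By~\eqref{eq;constterm} we have~$R(\alpha_F)=0$.
Theorem~\ref{thm;unfolding} then gives
\[
\alpha_F=R\big(\Lambda(\alpha_F)\big)=dR(T)\qquad\text{on $\Omega\times(t_0,\infty)$.}
\]
Thus the class of~$\alpha_F$ vanishes on every small open subset of~$X_M^\circ$.
By Section~\ref{sec;currents} it vanishes on~$X_M^\circ$, and Lemma~\ref{lemma;hodge} implies that~$F=0$.
\end{proof}

\begin{rem}
Borcherds' additive lift~\cite[Theorem~14.3]{Bo} maps the cusp forms of weight~$n/2+1$ for~$\SL_2(\ZZ)$ into~$M_n^0$.
It is injective, because the coefficient of the lift at a primitive~$\lambda\in N\cap C$ is, up to a fixed non-zero factor, the coefficient of index~$(\lambda,\lambda)/2$ of the cusp form.
Hence~$H^{2n+2}(\Or(L),\QQ)\neq0$ for every~$n\equiv2\bmod8$ with~$n\ge34$.
For~$n=18$ there are no such cusp forms, and we need a different source of modular forms.
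\end{rem}

\section{The case of K3 surfaces}\label{sec;K3}

In this section we specialize to~$n=18$ and prove Theorem~\ref{thm;K3}.
Note that~$\Or(L)=\Gamma\times\{\pm1\}$ and that~$-1$ acts trivially on~$X_L$.
We may therefore replace~$\Or(L)$ with~$\Gamma$ in Theorem~\ref{thm;injintro}.

We use two known consequences of the global Torelli theorem.
The first concerns Ricci-flat metrics; see~\cite[Chapter~12.K]{Besse}, and~\cite{Gi},~\cite{GKT},~\cite{BK} for its formulation in terms of homotopy quotients.

\begin{thm}\label{thm;torelli}
The period map identifies~$\cM$ with~$\Gamma\backslash X_L^\circ$.
The homotopy quotient~$X_L^\circ\times_\Gamma E\Gamma$ carries a smooth K3 bundle with fibrewise Ricci-flat metrics, and the composition
\[
X_L^\circ\times_\Gamma E\Gamma\longrightarrow B\Diff(K)\longrightarrow B\Gamma
\]
is homotopic to the natural projection.
\end{thm}

Since~$\Gamma$ acts properly, the homotopy quotient has the same rational cohomology as~$\cM$.
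This defines the last map of~\eqref{eq;chain}.

The second consequence concerns the elliptic K3 surfaces~$y^2=x^3+g_2x+g_3$, where~$g_2$ and~$g_3$ are binary forms of degrees~$8$ and~$12$; see~\cite{OO} and~\cite{NU}.
We denote by~$V_d$ the space of binary forms of degree~$d$.

\begin{thm}\label{thm;invariants}
Let~$M$ be the even unimodular lattice of signature~$(2,18)$.
The graded ring of modular forms with trivial character for~$\Or^+(M)$ is isomorphic to the ring of invariants~$\CC[V_8\oplus V_{12}]^{\SL_2}$, where the coefficients of~$g_2$ have weight~$4$ and those of~$g_3$ have weight~$6$.
\end{thm}

\begin{lemma}\label{lemma;count}
We have~$\dim M_{18}^0\ge2$.
\end{lemma}

\begin{proof}
The bidegrees in~$(g_2,g_3)$ that give weight~$18$ are~$(0,3)$ and~$(3,1)$.
By Theorem~\ref{thm;invariants}, the dimension of the space of modular forms of weight~$18$ is the multiplicity of~$V_0$ in~$\Sym^3V_{12}$ plus that of~$V_{12}$ in~$\Sym^3V_8$.

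By Hermite reciprocity,~$\Sym^3V_{12}\cong\Sym^{12}V_3$.
The invariants of a binary cubic are generated by its discriminant, which has degree~$4$, so the first multiplicity is~$1$.

Let~$p(k)$ be the number of partitions of~$k$ into at most~$3$ parts of size at most~$8$.
By the Cayley--Sylvester formula, the second multiplicity is~$p(6)-p(5)=7-5=2$.

The space of forms of weight~$18$ has therefore dimension~$3$, and~$M_{18}^0$ is the kernel of the linear functional~$F\mapsto c_F(0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm;K3}]
By Theorem~\ref{thm;torelli}, the composition of the maps~\eqref{eq;chain} is the restriction from~$\Gamma\backslash X_L$ to~$\Gamma\backslash X_L^\circ$.
By Theorem~\ref{thm;injintro}, its complexification in degree~$38$ is injective on a subspace of dimension~$\dim M_{18}^0$.
We conclude by Lemma~\ref{lemma;count}.
\end{proof}

The generalized Miller--Morita--Mumford classes of a K3 bundle are the fibre integrals of monomials in the Euler class and the first Pontryagin class of the vertical tangent bundle.
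Its Miller--Morita--Mumford numbers are the integrals of monomials in these classes and in the Pontryagin classes of the base.

\begin{cor}
There exists a smooth K3 bundle over a closed oriented~$38$-manifold, with fibrewise Ricci-flat metrics, whose Miller--Morita--Mumford numbers all vanish, but no positive multiple of which is the boundary of a K3 bundle over a compact oriented manifold.
\end{cor}

\begin{proof}
By Theorem~\ref{thm;K3} there is a class in~$H_{38}(X_L^\circ\times_\Gamma E\Gamma,\QQ)$ with non-zero image in~$H_{38}(\Gamma,\QQ)$.
By Thom's theorem, a non-zero multiple of it is represented by a closed oriented manifold, to which we pull back the bundle of Theorem~\ref{thm;torelli}.
The Miller--Morita--Mumford numbers vanish because~$38$ is not divisible by~$4$.
If a multiple of the bundle were a boundary, its monodromy class in~$H_{38}(\Gamma,\QQ)$ would be zero.
\end{proof}

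\section{The case of general signature}\label{sec;general}

In Section~\ref{sec;inj} we applied the unfolding to forms whose constant term vanishes identically.
In this section we return to the setting of Section~\ref{sec;unfolding}, with~$p,q\ge3$, and show that it is enough for the constant term to be exact.

\begin{proof}[Proof of Theorem~\ref{thm;exact}]
Let~$\alpha$ be a closed equivariant smooth form on~$X_M$ whose class lies in the kernel of~$R$.
Then~$R(\alpha)=d\beta$ for some equivariant smooth form~$\beta$ on~$X_N\times\RR_{>0}$.
By Theorem~\ref{thm;unfolding}, for every small~$\Omega\subset X_M$ we have
\[
R\big(\Lambda(\alpha)\big)-\alpha=\pm\, d\Lambda(\beta)\qquad\text{on $\Omega\times(t_0,\infty)$.}
\]
Hence the class~$R[\Lambda(\alpha)]-[\alpha]\in\cH^j(M)$ vanishes on every small open subset, and is zero by Section~\ref{sec;currents}.
This shows that~$[\alpha]$ lies in the image of~$R$.

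It remains to prove that~$R\circ R=0$ in cohomology.
Let~$W=\ZZ e\oplus\ZZ f$, and let~$Q$ be the unipotent radical of the stabilizer of~$W_\RR$ in~$\Or(L_\RR)$.
The Levi factor is~$\GL(W_\RR)\times\Or(N_\RR)$, and the corresponding horospherical decomposition is
\[
X_L\cong X_N\times\mathcal P\times Q,\qquad\text{where}\quad\mathcal P=\GL_2(\RR)/\Or(2).
\]
The composition~$R\circ R$ is the integration along the unipotent radical of the stabilizer of the flag~$\ZZ e\subset W$, modulo its integral points.
This radical is the semidirect product of~$Q$ with the unipotent subgroup of~$\SL(W_\RR)$ fixing~$e$, and the same holds for the integral points.

We may therefore compute~$R\circ R$, up to sign, in two steps.
Given a closed equivariant form on~$X_L$, we first integrate it over~$(Q\cap\Or(L))\backslash Q$.
The result is a closed form~$\eta$ on~$X_N\times\mathcal P$, which is equivariant under~$\Or(N)$ and invariant under~$\SL(W)\cong\SL_2(\ZZ)$.
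We then integrate~$\eta$ over the closed horocycles of~$\SL_2(\ZZ)\backslash\mathcal P$.
Since~$\SL_2(\ZZ)$ has no complex cohomology in positive degrees, the K\"unneth formula shows that~$\eta$ is cohomologous to a form pulled back from~$X_N$.
The integral of such a form over the horocycles is zero.
\end{proof}

\begin{rem}
By~\eqref{eq;constterm} and Theorem~\ref{thm;exact}, the class~$[\alpha_F]$ is the constant term of a cohomology class of~$\Or(L)$ if and only if~$c_F(0)=0$.
This explains the restriction to~$M_n^0$ in Theorem~\ref{thm;injintro}.
\end{rem}

\end{document}
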